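\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}

\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\res}{res}

\begin{document}

\title{Divisor problems for incomplete norm forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

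\begin{abstract}
We evaluate the mean value of every divisor function $\tau_\ell$ on incomplete norm forms of degree $k\geq 3$ in $n$ variables, with all lower order terms and a power saving, when $n=k-1$ or $n>k/\sqrt2$. The number field is arbitrary, and all irreducible binary cubic forms are included.
\end{abstract}

\maketitle

\section{Introduction}

For $\ell\geq 2$ let $\tau_\ell(m)$ be the number of ordered factorizations of $m$ into $\ell$ positive integers. Its mean value over $m\leq x$ is a polynomial in $\log x$ of degree $\ell-1$, up to a power saving. One expects the same on many thin polynomial sequences, but here the hyperbola method soon reaches its limit. It needs level of distribution $1-1/\ell$, while a sequence with $x^{\alpha}$ elements up to $x$ cannot have level beyond $\alpha$. If $\alpha=1-1/\ell$, the factorizations into nearly equal parts are out of reach, and discarding them leaves a logarithmic saving. If $\alpha<1-1/\ell$, a positive proportion of all factorizations is out of reach. In this paper we pass this barrier, for all $\ell$, in the case of incomplete norm forms.

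Let $K$ be any number field of degree $k\geq 3$, let $n<k$, and let $\omega_1,\ldots,\omega_n$ be integers of $K$ that are linearly independent over $\QQ$. Put
$$f(\bx):=c\,N_{K/\QQ}(x_1\omega_1+\ldots+x_n\omega_n),$$
where $c\in\QQ^\times$ is such that $f$ has integral coefficients. Let $\mathcal R\subseteq\RR^n$ be a bounded set of positive volume such that the $t$-neighbourhood of its boundary has volume $O(t)$ for $t\leq 1$, for instance a bounded region with piecewise smooth boundary. With $\mathcal R_X=X\cdot\mathcal R$ we consider
$$\mathcal M_\ell(\mathcal R_X):=\sum_{0\neq\bx\in\mathcal R_X\cap\ZZ^n}\tau_\ell(|f(\bx)|).$$
The local information is carried by
\begin{equation}\label{defZ}
\begin{split}
Z_\ell(s)&:=\prod_p\Bigl(1-\frac1p\Bigr)^{-1}\int_{\ZZ_p^n}\tau_\ell(|f(\bx)|_p^{-1})\,|f(\bx)|_p^{s}\dd\bx\qquad(\Re s>0),\\
C_\ell&:=\prod_p\Bigl(1-\frac1p\Bigr)^{\ell-1}\int_{\ZZ_p^n}\tau_\ell(|f(\bx)|_p^{-1})\dd\bx,
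\end{split}
\end{equation}
where the primes are taken in increasing order. In Section \ref{secL} we show that for $n\geq 2k/3$ both products converge, that $C_\ell>0$, and that $s^\ell Z_\ell(s)$ extends holomorphically to $\Re s>-1/10$ with value $C_\ell$ at $s=0$.

\begin{theorem}\label{thm1}
Suppose that $n=k-1$ or $n>k/\sqrt2$. For every $\ell\geq2$ there is $\delta=\delta(k,\ell)>0$ such that
$$\mathcal M_\ell(\mathcal R_X)=\res_{s=0}\Bigl(Z_\ell(s)\int_{\mathcal R_X}|f(\bx)|^s\dd\bx\Bigr)+O(X^{n-\delta})$$
as $X\to\infty$. The main term is $X^n$ times a polynomial in $\log X^k$ of degree $\ell-1$ with leading coefficient $C_\ell\,{\rm vol}(\mathcal R)/(\ell-1)!$.
\end{theorem}

Note that $k-1>k/\sqrt2$ for $k\geq4$. The remaining case $(k,n)=(3,2)$ covers every irreducible binary cubic form (see \cite[Lemma 2.1]{HBM}). For instance, there are polynomials $P_\ell$ with
$$\sum_{1\leq x,y\leq X}\tau_\ell(x^3+2y^3)=X^2P_\ell(\log X)+O(X^{2-\delta}).$$

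The closest earlier result is due to Blomer \cite{Bl}. For $K$ Galois, $n=k-1$ and $\ell=k$ he obtained the leading term with relative error $O((\log X)^{-1/(k-1)+\eps})$. For binary cubic forms, Greaves \cite{Gr} proved a power saving when $\ell=2$, and Daniel found the leading term when $\ell=3$ (see the account in \cite{Bl}). All these results have $n/k\geq 1-1/\ell$. In the borderline case $\ell=2$, $f=x^4+y^4$, which Theorem \ref{thm1} does not cover, a power saving was recently achieved by Leung and Pandey \cite{LP}. Prime values of $f$ were counted asymptotically by Heath-Brown \cite{HB} and Heath-Brown--Moroz \cite{HBM} for binary cubics, and by Maynard \cite{Ma} for $n\geq 3k/4$ and $\omega_j=\omega^{j-1}$. Lachand \cite{La} extended the former method to a class of bounded multiplicative functions. These four papers do not give power savings.

It seems plausible that Theorem \ref{thm1} holds for all $n>k/2$, but we cannot prove this. For $n=k/2$ it can fail, since $f$ may be a square. We have not tried to compute $\delta$.

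The proof runs as follows. After factorizing in $K$, we have to count integers $y_1,\ldots,y_\ell$ of sizes $P_1,\ldots,P_\ell$ whose product lies in the span $V$ of the $\omega_j$. If some $P_i$ exceeds $X^{1-n/k}$ by a small power of $X$, the lattice point argument of \cite{Bl,Ma} applies. We show that the count hardly changes when the sizes are redistributed with their product fixed, so that one may always assume this.

The main tool is a bound for bilinear forms over $ab\in V$ (Lemma \ref{bilinear}) which remains valid when $a$ and $b$ have the same size. For $n\leq 3k/4$ this point lies outside the ranges of \cite{HB,Ma}. We reach it by fixing $b$ modulo a large auxiliary modulus before applying Cauchy's inequality, in the spirit of Munshi's conductor lowering \cite{Mu}. Skew lattices are controlled by a second moment bound (Lemma \ref{moment}). Its proof develops an iteration idea from \cite{Ma}, but it works for every subspace $V$.

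For binary cubic forms the bilinear bound builds on Heath-Brown's dispersion argument \cite{HB}, and one further configuration remains, namely three factors of equal size. We treat it by Jutila's circle method \cite{Ju} with inert primes as moduli. The complete exponential sums turn out to be essentially quadratic characters, so there is cancellation in the sum over the moduli. Cancellation of this kind is also exploited in \cite{LP} and \cite{BMW}.\\

\textbf{Notation:} We write $\OO$ for the ring of integers of $K$, $\OO^\vee$ for the inverse different, $N$ for the absolute norm of ideals and elements, and $K_\RR=K\otimes\RR$. Ideals are non-zero and integral unless stated otherwise. For $x\in K_\RR$ let $|x|=\max_\sigma|x^\sigma|$, where $\sigma$ runs over the embeddings of $K$, let $\|x\|$ be the distance from $x$ to $\OO^\vee$, and let $\psi(x)=e(\Tr x)$ with $e(t)=e^{2\pi it}$. Fourier transforms on $K_\RR$ refer to the pairing $\psi(xy)$. Put
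$$L=\ZZ\omega_1+\ldots+\ZZ\omega_n,\qquad V=\QQ L,\qquad r=k-n,\qquad d=k-2r.$$
We identify $L\subseteq V_\RR$ with $\ZZ^n\subseteq\RR^n$. Let $W$ be the orthogonal complement of $V$ for the trace form, so that $\dim W=r$, and let $W_0=W\cap\OO^\vee$. We always have $r/k\leq1/3$, and $n>k/\sqrt2$ implies $r/k<3/10$.

The parameter $X$ is sufficiently large. Implied constants may depend on $K$, $L$, $c$, $\ell$, $\mathcal R$ and on fixed small numbers such as $\eps$ and $\eta$. Exponents written as $O(1)$ depend only on $k$ and $\ell$.

\section{Arithmetic preliminaries}

A lattice $\Lambda\subseteq K_\RR$ of rank $j$ with successive minima $\lambda_1\leq\ldots\leq\lambda_j$ has $\det\Lambda\asymp\lambda_1\cdots\lambda_j$, and it has a basis $(e_i)$ with $|\sum t_ie_i|\asymp\sum|t_i|\lambda_i$ for real $t_i$; see e.g.\ \cite[Section 4]{Ma}. Hence
\begin{equation}\label{count}
|\{x\in\Lambda:|x|\leq B\}|\asymp\prod_{i\leq j}\Bigl(1+\frac B{\lambda_i}\Bigr),\qquad |\{x\in\Lambda:0<|x|\leq B\}|\ll\Bigl(\frac B{\lambda_1}\Bigr)^j,
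\end{equation}
with constants depending only on $k$. Every non-zero $x$ in a fractional ideal $\fn$ satisfies $|x|\geq(N\fn)^{1/k}$. By Dirichlet's unit theorem, an ideal has $O(X^\eps)$ generators of size at most $X^{O(1)}$, and a non-zero integer of size at most $X^{O(1)}$ has $O(X^\eps)$ divisors of such size. We refer to this as the divisor bound.

For an ideal $\fn$ let $\rho(\fn):=[\OO:L+\fn]$. This is a divisor of $N\fn$, it is multiplicative on ideals of coprime norms, and $[L:L\cap\fn]=N\fn/\rho(\fn)$. Since the first minimum of $L\cap\fn$ is at least $(N\fn)^{1/k}$, we have
\begin{equation}\label{rho}
\rho(\fn)\ll(N\fn)^{r/k},\qquad |\{x\in L\cap\fn:0<|x|\leq X\}|\ll X^n(N\fn)^{-n/k}.
\end{equation}
In particular, $\rho(\fn)=1$ if $N\fn=p^j$ with $jr<k$ and $p$ a large prime. If $r/k<3/10$, this applies for $j\leq3$, while $\rho(\fn)^{9/4}/N\fn\ll p^{-13j/40}$ for $j\geq4$. Comparison with an Euler product gives
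\begin{equation}\label{rhomean}
\sum_{N\fn\leq T}\frac{\rho(\fn)^{9/4}}{N\fn}\ll T^\eps\qquad(r/k<3/10).
\end{equation}

Let $F(\fn):=\tau_\ell(|c|N\fn)$, where $\tau_\ell$ vanishes on non-integers, and define $g$ by
\begin{equation}\label{defg}
F(\fn)=\sum_{\fm\fn_1\cdots\fn_\ell=\fn}g(\fm).
\end{equation}
Write $\fn_p$ for the part of $\fn$ above $p$. Like $F$, the function $g$ is a product of local factors, say $g(\fm)=\prod_pg_p(\fm_p)$. If $|c|_p=1$, then $g_p(\OO)=1$, and $g_p(\fm)=\ell-\ell=0$ for $N\fm=p$. So on the support of $g$ the norm is squarefull apart from finitely many primes, and
\begin{equation}\label{gbound}
g(\fm)\ll(N\fm)^\eps,\qquad\sum_{N\fm\leq T}|g(\fm)|\ll T^{1/2+\eps}.
\end{equation}

\section{Lattice points}

The first lemma is a smooth version of the level of distribution in \cite{Bl,Ma}.

\begin{lemma}\label{typeI}
Let $1\leq D\leq X^k$. For each ideal $\fd$ let $w_\fd$ be a smooth function on $V_\RR$, supported in a fixed ball and bounded by $1$ together with its first derivatives. Then
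$$\sum_{N\fd\leq D}\Bigl|\sum_{x\in L\cap\fd}w_\fd\Bigl(\frac xX\Bigr)-\frac{\rho(\fd)}{N\fd}X^n\int_{V_\RR}w_\fd(x)\dd x\Bigr|\ll D+X^{n-1+\eps}D^{1/n}.$$
\end{lemma}

\textbf{Proof.} Let $\lambda_i$ be the minima of $L\cap\fd$, and use a reduced basis. If $\lambda_n\leq X$, the mean value theorem bounds the difference by $O(\lambda_nX^{-1}\prod_iX/\lambda_i)$. Otherwise both terms are $O(\prod_{i<n}(1+X/\lambda_i))$. In either case we get $O(1+(X/\lambda_1)^{n-1})$. Now $\lambda_1\ll D^{1/n}$, and a non-zero $v\in L$ of this size lies in $O(X^\eps)$ ideals. It remains to note that the sum of $|v|^{1-n}$ over such $v$ is $O(D^{1/n})$. \qed\\

For $a\in\OO$ put
$$\Lambda(a):=\{b\in\OO:ab\in V\},\qquad\nu(a,B):=|\{b\in\Lambda(a):|b|\leq B\}|.$$
For $a\neq0$ the lattice $\Lambda(a)$ has rank $n$, and we denote its last minimum by $\lambda_n(a)$.

\begin{lemma}\label{moment}
Suppose that $n>2r$. Let $A\geq1$ and $B\geq B_0:=A^{r/n}$. Then
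$$\sum_{0<|a|\leq A}\nu(a,B)^2\ll A^dB^{2n+\eps},\qquad\sum_{\substack{0<|a|\leq A\\ \lambda_n(a)>B}}\nu(a,B)^2\ll A^dB^{2n+\eps}\Bigl(\frac{B_0}B\Bigr)^2.$$
The same bounds hold with $yV$ in place of $V$, uniformly in $y\in K^\times$.
\end{lemma}

\textbf{Proof.} Call $(b_1,b_2)\in\OO^2$ \emph{generic} if $\dim(b_1W+b_2W)=2r$, and \emph{exceptional} otherwise. For a generic pair, the $a\in\OO$ with $ab_1,ab_2\in V$ form a lattice $\Lambda(b_1,b_2)$ of rank $d$. For any $A,B\geq1$ consider the triples $(a,b_1,b_2)$ with $0<|a|\leq A$, $b_i\in\Lambda(a)$ and $|b_i|\leq B$. Let $G(A,B)$ and $E(A,B)$ be the numbers of those in which $(b_1,b_2)$ is generic and exceptional, respectively.

\emph{Step 1.} We claim that
\begin{equation}\label{Ebound}
E(A,B)\ll A^dB^{2n+\eps}(B_0/B)^2\qquad(B\geq B_0).
\end{equation}
The pair $(0,0)$ contributes $O(A^k)$. For any other pair there is an integer $0\leq j\leq k$ with $|b_1^\sigma+jb_2^\sigma|\geq|b_2^\sigma|/2$ for all $\sigma$, since each $\sigma$ excludes at most one $j$. Replacing $b_1$ by $b_1+jb_2$, we may assume that $0<|b_1|\ll B$ and that $\gamma=b_2/b_1$ satisfies $|\gamma|\leq2$. Fix $h=\dim(W+\gamma W)\in[r,2r-1]$.

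The fibre over $\gamma$ of the semialgebraic map
$$(W_\RR\cap K_\RR^\times)\times W_\RR\to K_\RR,\qquad(w,w')\mapsto w'/w,$$
has dimension $\dim(W\cap\gamma^{-1}W)=2r-h$, where $\gamma^{-1}W$ denotes the preimage of $W$. Indeed this rational subspace is non-zero and hence contains an invertible element. So $\gamma$ lies in a fixed bounded semialgebraic set of dimension at most $h$. Such a set can be covered by $O(t^{-h})$ balls of radius $t$, for any $0<t\leq1$ (see \cite[Chapter 5]{YC}). The set does not change when $W$ is replaced with $y^{-1}W$, and no other constant in the proof depends on $V$. This gives the uniformity in $y$.

Let $\mathfrak g=\{x\in\OO:\gamma x\in\OO\}$. As $b_1\in\mathfrak g$, we may assume that $T^k\leq N\mathfrak g<(2T)^k$ for a power of two $T$ with $1\leq T\ll B$. Two different $\gamma,\gamma'$ of this kind satisfy $|\gamma-\gamma'|^k\geq N(\gamma-\gamma')\geq(2T)^{-2k}$, so there are $O(T^{2h})$ of them. Given $\gamma$, the element $ab_1$ is a non-zero point of $\mathfrak g\cap(W+\gamma W)^\perp$. By \eqref{count} it has $O((AB/T)^{k-h})$ possible values, and each determines $O(B^\eps)$ triples. Hence
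$$E(A,B)\ll A^k+B^\eps\sum_{r\leq h<2r}\bigl((AB)^{k-h}+A^{k-h}B^{2h}\bigr).$$
Since $n>2r$, we have $(AB)^{k-h}\leq A^k(B/B_0)^n$ and $A^{k-h}B^{2h}\leq A^k(B/B_0)^{nh/r}$, and both exponents of $B/B_0$ are at most $2n-2$. As $A^k(B/B_0)^{2n}=A^dB^{2n}$, this proves \eqref{Ebound}.

\emph{Step 2.} Call $\vartheta\geq0$ \emph{admissible} if $G(A,B)\ll A^dB^{2n+\vartheta}$ for all $A,B\geq1$. Trivially $\vartheta=2r$ is admissible. We show that for admissible $\vartheta$ both bounds of the lemma hold with an extra factor $B_0^\vartheta$.

Given $a$, consider the numbers $Z=B,B/2,B/4,\ldots$ for which more than half of the $\nu(a,Z)^2$ pairs of size at most $Z$ in $\Lambda(a)$ are generic. The $a$ for which there is no such $Z$ contribute at most $2E(A,B)$. For the other $a$ let $Z(a)\geq1$ be the smallest such $Z$. By \eqref{count} we have $\nu(a,Z)\ll\nu(a,Z/2)$, and at scale $Z(a)/2$ at least half of the pairs are exceptional. Therefore
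$$\sum_{\substack{0<|a|\leq A\\ Z(a)=Z}}\nu(a,Z)^2\ll\min\bigl(G(A,Z),E(A,Z)\bigr)\ll A^dZ^{2n+\eps}B_0^\vartheta\min\Bigl(1,\frac{B_0}Z\Bigr)^2,$$
where we use $G$ for $Z\leq B_0$ and \eqref{Ebound} for $Z>B_0$. Again by \eqref{count} we have $\nu(a,B)\ll(B/Z)^n\nu(a,Z)$, and the exponent improves to $n-1$ if $\lambda_n(a)>B$. Summing over $Z$ gives the claim.

\emph{Step 3.} Let $\vartheta$ be admissible and $B\geq1$. Put $A_0=B^{2r/d}$ and $\vartheta'=2r^2\vartheta/(nd)$, and note that $2r^2<nd$. If $A\leq A_0$, then $B_0\leq B^{2r^2/(nd)}\leq B$, and Step 2 gives $G(A,B)\ll A^dB^{2n+\vartheta'+\eps}$. If $A>A_0$, we sort the $O(B^{2k})$ generic pairs by the first minimum of $\Lambda(b_1,b_2)$. With $A'\geq1$ running through $A_0,A_0/2,\ldots$, we obtain from \eqref{count} that
$$G(A,B)\ll\Bigl(\frac A{A_0}\Bigr)^dB^{2k}+\sum_{A'}\Bigl(\frac A{A'}\Bigr)^dG(A',B)\ll A^dB^{2n+\vartheta'+\eps}.$$
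So $\vartheta'+\eps$ is admissible. By iteration every $\vartheta>0$ is admissible, and the lemma follows from Step 2. \qed

\section{Bilinear forms I}\label{secB1}

In this and the next section let $X=AB$, and let $\alpha,\beta:\OO\to\mathbb C$ be bounded by $1$ and supported on $0<|a|\leq A$ and $0<|b|\leq B$, respectively. We call $\beta$ \emph{$U$-flat} if
\begin{equation}\label{flat}
\sum_b\beta(b)\psi(\xi b)\ll1
\end{equation}
for all $\xi\in K_\RR$ such that $\|q\xi\|\leq U/B$ for some integer $1\leq q\leq U$.

\begin{lemma}\label{bilinear}
Suppose that $n>k/\sqrt2$ or $(k,n)=(3,2)$. For every $\eta>0$ there is $\delta=\delta(k,\eta)>0$ with the following property. If $B\leq A\leq B^{n/r-\eta}$ and $\beta$ is $X^\eta$-flat, then
$$\mathcal B:=\sum_{ab\in V}\alpha(a)\beta(b)\ll X^{n-\delta}.$$
\end{lemma}

In this section we prove the lemma for $n>k/\sqrt2$. By hypothesis $BA^{-r/n}\geq X^{\eta/k^2}$. Let $\eta_1>0$ be small in terms of $k$ and $\eta$, and choose a prime
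$$p\asymp BA^{-r/n}X^{-\eta_1},\qquad\text{so that}\quad B_1:=B/p\asymp A^{r/n}X^{\eta_1}.$$
Then $X^{\eta_1}\leq p\leq B$. Since $B\leq A$ and $2n^2>k^2$, we also have
\begin{equation}\label{sqrt2}
B^{2r}p^{-r}A^{-d}\ll A^{(k^2-2n^2)/n}X^{r\eta_1}\leq X^{-\eta_1}.
\end{equation}
This inequality is the source of the threshold $k/\sqrt2$. Let $R=X^{\eta_2}$ with $\eta_2>0$ small in terms of $k$ and $\eta_1$. Giving $\mathbb T=W_\RR/W_0$ total measure $1$, we have
$$\mathcal B=\int_{\mathbb T}S(\theta)\dd\theta,\qquad S(\theta)=\sum_{a,b}\alpha(a)\beta(b)\psi(\theta ab).$$
Let $\mathfrak M$ be the set of $\theta\in\mathbb T$ such that $tp\theta$ lies within $pR/X$ of $W_0$ for some integer $1\leq t\leq R$. Let $\mathcal B_1$ and $\mathcal B_2$ be the contributions of $\mathfrak M$ and of its complement $\mathfrak M^c$. As $p$ is large, the maps $x\mapsto\psi(\mu x/p)$ with $\mu\in W_0/pW_0$ are precisely the $p^r$ characters of $\OO/(L+p\OO)$.

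We start with $\mathcal B_1$. Every $\theta\in\mathfrak M$ can be written as $\mu/p+\mu'/t+z$ with $\mu,\mu'\in W_0$, $t\leq R$ and $|z|\leq R/X$. For given $\mu$ modulo $p$ these $\theta$ have measure $\ll R^{O(1)}X^{-r}$. If $\mu\in pW_0$, then $\|t\theta a\|\leq R^2/B$, and $S(\theta)\ll A^k$ by \eqref{flat}.

Otherwise $\fq=\{x\in\OO:x\mu/p\in\OO^\vee\}$ is a divisor of $(p)$ different from $\OO$, and each $\fq$ arises from at most $\rho(\fq)$ classes $\mu$. We split $a$ and $b$ into classes modulo $t$, insert smooth cut-offs, and separate the variables in $\psi(zab)$ by Fourier inversion. This costs a factor $R^{O(1)}$. The matrix $(\psi(\mu ab/p))_{a,b\in\OO/\fq}$ has norm $(N\fq)^{1/2}$. Since $p\leq B\leq A$, a class modulo $\fq$ contains $O(A^k/N\fq)$ values of $a$ and $O(B^k/N\fq)$ values of $b$. Thus $S(\theta)\ll R^{O(1)}X^k(N\fq)^{-1/2}$, and \eqref{rho} gives
$$\mathcal B_1\ll R^{O(1)}X^np^{-1/6}.$$
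This is acceptable if $\eta_2$ is small enough.

We turn to $\mathcal B_2$. The set $\mathfrak M^c$ is invariant under translation by $p^{-1}W_0$, so only pairs with $ab\in L+p\OO$ contribute. For $v\in\OO/p\OO$ let $\Gamma_v$ be the lattice of $a\in\OO$ with $av\in L+p\OO$. The image of $v\mapsto av$ in $\OO/(L+p\OO)$ has index $\rho((a,p))$, so a given $a$ lies in $\Gamma_v$ for exactly $p^n\rho((a,p))$ classes $v$. By \eqref{count} the sum of $\rho((a,p))$ over $0<|a|\leq A$ is $O(A^k)$.

Fix non-negative Schwartz functions $\Phi_1,\Phi_2$ on $K_\RR$ that are at least $1$ on the unit ball and have non-negative Fourier transforms, such that $\Phi_1$ is supported on $|x|\leq2$ and $\widehat\Phi_2$ on $|x|\leq1/(2k)$. (Take $\Phi_1$ and $\widehat\Phi_2$ to be convolution squares of suitable even bump functions.) By Cauchy's inequality,
$$|\mathcal B_2|^2\ll A^kp^n\sum_v\sum_{a\in\Gamma_v}\Phi_1\Bigl(\frac aA\Bigr)\Bigl|\int_{\mathfrak M^c}\sum_{b\equiv v\,(p)}\beta(b)\psi(\theta ab)\dd\theta\Bigr|^2.$$
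If we open the square, the sum over $a$ is non-negative by Poisson summation. We may therefore replace $\beta(b)$ with $\Phi_2(b/B)$; this is the classical majorant principle. By Poisson summation in $b$, the new sum over $b\equiv v$ is bounded in absolute value by the sum over $b\equiv0$, which is non-negative. Hence
\begin{equation}\label{B2}
|\mathcal B_2|^2\ll A^kp^{2n}\sum_{|a|\leq2A}\rho((a,p))\,m(a)^2,\qquad m(a):=\int_{\mathfrak M^c}\sum_{b\in\OO}\Phi_2\Bigl(\frac b{B_1}\Bigr)\psi(p\theta ab)\dd\theta.
\end{equation}
Extending the integral to $\mathbb T$ and using \eqref{count}, we see that $m(a)\ll\nu(a,B_1)$. Put $\Delta=A^dB_1^{2n}$. Since $A^kp^{2n}\Delta=X^{2n}$, it suffices to bound the sum over $a$ by $\Delta$ times a negative power of $X$. We distinguish five cases.

(i) The term $a=0$ contributes $O(p^rB_1^{2k})=O(\Delta X^{-\eta_1})$ by \eqref{sqrt2}.

(ii) Suppose that $a\neq0$ and $(a,p)=\fq\neq\OO$. There are $O(1)$ such $\fq$. Put $T=(N\fq)^{1/k}\in[p^{1/k},p]$. By Minkowski's theorem there is $0\neq y\in\fq^{-1}$ with $|y|\ll1/T$. Then $ya\in\OO$ has size $O(A/T)$, and $ab\in V$ is equivalent to $(ya)b\in yV$. By \eqref{rho} and Lemma \ref{moment} the contribution is $\ll T^{r-d}\Delta X^\eps\leq\Delta X^\eps p^{-1/k}$.

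In the remaining cases $a\neq0$ and $\rho((a,p))=1$.

(iii) The $a$ with $\lambda_n(a)>B_1$ contribute $O(\Delta X^{\eps-2\eta_1})$ by Lemma \ref{moment}.

(iv) Suppose that $\lambda_n(a)\leq B_1$ and $\rho((a))(2A)^k>R\,Na$. The first minimum of $a^{-1}L$ is at least $(Na)^{-1/k}$. The lattice $a^{-1}(L\cap(a))$ has index $Na/\rho((a))$ in $a^{-1}L$ and bounded index in $\Lambda(a)$. Thus $\det\Lambda(a)\gg(Na)^{r/k}/\rho((a))$, while $\nu(a,B_1)\ll B_1^n/\det\Lambda(a)$. By Rankin's trick, \eqref{rhomean} and $2r/k+1/4<1$, the contribution is
$$\ll B_1^{2n}X^\eps\sum_{N\fn\leq(2A)^k}\frac{\rho(\fn)^2}{(N\fn)^{2r/k}}\Bigl(\frac{\rho(\fn)A^k}{R\,N\fn}\Bigr)^{1/4}\ll\Delta X^{\eps}R^{-1/4}.$$

(v) Finally let $\lambda_n(a)\leq B_1$ and $t(2A)^k\leq R\,Na$, where $t=\rho((a))$. In particular $t\leq R$. We show that $m(a)=0$. If the integrand in \eqref{B2} does not vanish at $\theta\in W_\RR$, then $p\theta a=\mu+z$ with $\mu\in\OO^\vee$ and $|z|\leq1/(2kB_1)$. For $b\in\Lambda(a)$ with $|b|\leq B_1$, the integer $\Tr(\mu b)=-\Tr(zb)$ has absolute value at most $1/2$ and so vanishes. These $b$ span $a^{-1}V$, hence $\mu/a\in W$. Now $\mu/a$ pairs integrally with $L+(a)\supseteq t\OO$, so $t\mu/a\in W_0$. Moreover,
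$$\Bigl|tp\theta-\frac{t\mu}a\Bigr|\leq t|z|\frac{|a|^{k-1}}{Na}\leq\frac R{AB_1}=\frac{pR}X.$$
Thus $\theta\in\mathfrak M$, and $m(a)=0$. This proves Lemma \ref{bilinear} for $n>k/\sqrt2$.

\section{Bilinear forms II}

We now prove Lemma \ref{bilinear} for $(k,n)=(3,2)$. Write $W_0=\ZZ\xi_0$. Let $\bb\in\ZZ^3$ be the coordinate vector of $b$ in an integral basis, and $\ba\in\ZZ^3$ that of $\xi_0a$ in the dual basis of $\OO^\vee$. Then $ab\in V$ means $\ba\cdot\bb=0$, and the Euclidean lengths satisfy $|\ba|\ll A$, $|\bb|\ll B$. For any two orthogonal integer vectors, the product of the corresponding elements of $\OO^\vee$ and $\OO$ lies in a fixed lattice of rank $2$. So the divisor bound gives
\begin{equation}\label{orth}
|\{(\ba,\bb):\ba\cdot\bb=0,\ 0<|\ba|\leq A',\ 0<|\bb|\leq B'\}|\ll(A'B')^{2+\eps}.
\end{equation}
Let $J=X^{\eta_1}$ with $\eta_1>0$ small in terms of $\eta$, and put
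$$Q=\frac{B^2}{AJ},\qquad Q_1=Q^{7/8},\qquad Q_2=Q^{1/8},$$
so that $X^{\eta/4}\leq Q\leq B$. We remove from the support of $\beta$ all $\bb$ with $\gcd(\bb)\geq Q_2$. By \eqref{orth} this changes $\mathcal B$ by $O(X^{2+\eps}/Q_2)$, and \eqref{flat} still holds with $B^3/Q_2$ on the right-hand side.

Let $T(\ba)=\sum_{\ba\cdot\bb=0}\beta(\bb)$, and let $\sum^*$ denote a sum over primitive vectors of length $O(A)$. Then $\mathcal B\ll\sum^*A|\ba|^{-1}|T(\ba)|$. By \eqref{orth} the terms with $|\ba|\leq A/J$ contribute $O(X^{2+\eps}/J)$. Choose a smooth even function $0\leq\Phi\leq1$, supported on $J^{-1}\ll|\bx|\ll1$ and with $j$-th derivatives $O(J^j)$, such that $\Phi(\ba/A)=1$ for the other terms. By Cauchy's inequality these contribute $O((A^3D)^{1/2})$, where
$$D:=\sideset{}{^*}\sum_\ba\Phi(\ba/A)|T(\ba)|^2.$$
It therefore suffices to prove
\begin{equation}\label{Dgoal}
D\ll AB^4X^\eps\bigl(J^{-1}+J^{O(1)}Q_2^{-1}\bigr).
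\end{equation}

Let $q=p_1p_2$ with primes $p_i\in[Q_i,2Q_i]$, and let $\mathbb E$ denote the average over such $q$. Each $\bb$ in the support of $\beta$ defines a point $v\in\mathbb P^2(\ZZ/q\ZZ)$, and we write $\bb\in v$. Two vectors define the same point if and only if $q\mid\bb_1\times\bb_2$. For primitive $\ba$ only $O(Q)$ points $v$ occur in $T(\ba)$, so Cauchy's inequality gives
$$D\ll Q\sideset{}{^*}\sum_\ba\Phi(\ba/A)\sum_{\substack{\ba\cdot\bb_1=\ba\cdot\bb_2=0\\ q\mid\bb_1\times\bb_2}}\beta(\bb_1)\overline{\beta(\bb_2)}.$$
Parallel vectors $\bb_1,\bb_2$ are multiples of one primitive vector. Summing dyadically over its length and using \eqref{orth}, we see that they contribute $O(QX^{2+\eps})=O(AB^4X^\eps/J)$. Otherwise $\ba=\pm(\bb_1\times\bb_2)/(qt)$, where $qt=\gcd(\bb_1\times\bb_2)$ and $t\ll J^2$. By M\"obius inversion these terms give
\begin{equation}\label{offdiag}
2Q\sum_{t\ll J^2}\sum_{s\geq1}\mu(s)\sum_{qts\mid\bb_1\times\bb_2}\beta(\bb_1)\overline{\beta(\bb_2)}\,\Phi\Bigl(\frac{\bb_1\times\bb_2}{qtA}\Bigr).
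\end{equation}
We average over $q$. The number of non-parallel pairs with $\gcd(\bb_1\times\bb_2)\geq G$ is $O(B^6/G)$. Indeed their primitive normal vector $\ba$ has length $O(B^2/G)$, and each $\ba$ belongs to $O(B^4/|\ba|^2)$ pairs by \eqref{count}. Taking $G=QJ^2$ and using the divisor bound for $qts$, we find that the terms with $s>J^2$ contribute $O(AB^4X^\eps/J)$ on average.

For $s\leq J^2$ we have $(q,ts)=1$. We expand the condition $ts\mid\bb_1\times\bb_2$ into additive characters modulo $ts$. After inserting smooth cut-offs, we expand the weight into a Fourier series in $(\bb_1/B,\bb_2/B)$. Its coefficients are $O(1)$ and become negligible beyond $J^{O(1)}$, uniformly in $q$. So the rest of \eqref{offdiag} is on average
\begin{equation}\label{cells}
\ll1+\frac{J^{O(1)}}Q\max_\gamma\ \mathbb E\,q^2\sum_{v\in\mathbb P^2(\ZZ/q\ZZ)}\Bigl|\sum_{\bb\in v}\gamma(\bb)\Bigr|^2.
\end{equation}
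Here $\gamma(\bb)=\beta(\bb)e(\mathbf z\cdot\bb)$, where $\mathbf z$ is independent of $q$ and lies within $J^{O(1)}/B$ of a rational point with denominator $O(J^4)$. By flatness, $\sum_\bb\gamma(\bb)\ll B^3/Q_2$. Since $B^6/Q=AB^4J$, the bound \eqref{Dgoal} follows once we show that the average in \eqref{cells} is $O(B^{6+\eps}/Q_2)$.

We remove the two primes one at a time. For a lattice $\Gamma\subseteq\ZZ^3$ of full rank with dual $\Gamma^*$ put $\widehat\gamma_\Gamma(\xi)=\sum_{\bb\in\Gamma}\gamma(\bb)e(\xi\cdot\bb)$. If $p\geq Q_2$ is a prime not dividing $\det\Gamma$, then Cauchy's inequality and Parseval's identity on $\Gamma/p\Gamma$ give
\begin{equation}\label{onestep}
p^2\sum_{v\in\mathbb P^2(\FF_p)}\Bigl|\sum_{\bb\in\Gamma,\ \bb\in v}\gamma(\bb)\Bigr|^2\leq|\widehat\gamma_\Gamma(0)|^2+\sum_{0\neq\xi\in p^{-1}\Gamma^*/\Gamma^*}|\widehat\gamma_\Gamma(\xi)|^2.
\end{equation}
We use the large sieve in the following form, which follows from duality and Poisson summation. Suppose that $\Gamma\supseteq p_1\ZZ^3$, that $\Xi\subseteq\RR^3/\Gamma^*$, and that every ball of radius $1/B$ contains at most $M$ points of the preimage of $\Xi$ in $\RR^3$. Then
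\begin{equation}\label{LS}
\sum_{\xi\in\Xi}|\widehat\gamma_\Gamma(\xi)|^2\ll M\frac{B^3}{\det\Gamma}\sum_{\bb\in\Gamma}|\gamma(\bb)|^2\ll M\Bigl(\frac{B^3}{\det\Gamma}\Bigr)^2.
\end{equation}

Fix $p_1$ and $v_1\in\mathbb P^2(\FF_{p_1})$, and let $\Gamma=\ZZ v_1+p_1\ZZ^3$. Then $\det\Gamma=p_1^2$, and $p_1\Gamma^*$ consists of the $\mathbf h\in\ZZ^3$ with $\mathbf h\cdot v_1\equiv0\pmod{p_1}$. Call $v_1$ bad if there is such an $\mathbf h$ with $0<|\mathbf h|\leq Q_2^2$. The proportion of bad $v_1$ is $O(Q_2^6/Q_1)=O(1/Q_2)$. Each inner sum in \eqref{cells} is $O(B^3/q^2)$, because $q\ll B$, so the bad $v_1$ contribute $O(B^6/Q_2)$.

For the other $v_1$, the non-zero frequencies in \eqref{onestep}, taken for all $p=p_2$ together, are $\gg1/Q_1\geq1/B$ apart. Thus \eqref{LS} holds with $M\ll1$, and the average in \eqref{cells} is at most
$$\mathbb E\,p_1^2\sum_{v_1}\Bigl|\sum_{\bb\in v_1}\gamma(\bb)\Bigr|^2+O(B^{6+\eps}/Q_2).$$
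Now apply \eqref{onestep} and \eqref{LS} with $\Gamma=\ZZ^3$ and all $p=p_1$. A ball of radius $1/B$ contains $O(1)$ frequencies for each $p_1$. Every frequency has a non-integral coordinate, and such coordinates belonging to different primes differ by $\gg Q_1^{-2}$. Hence $M\ll1+Q_1^2/B$, and the last average is
$$\ll\Bigl|\sum_\bb\gamma(\bb)\Bigr|^2+B^{6+\eps}\Bigl(\frac1{Q_1}+\frac{Q_1}B\Bigr)\ll\frac{B^{6+\eps}}{Q_2}.$$
This proves \eqref{Dgoal} and completes the proof of Lemma \ref{bilinear}.

\section{Decomposition and rescaling}\label{secD}

We return to $\mathcal M_\ell(\mathcal R_X)$. Let $Y$ be a small power of $X$, to be chosen last. The real zeros of $f$ form a finite union of proper subspaces. Let $\mathcal Z$ be the union of these with the boundary of $\mathcal R$. Choose a smooth function $0\leq w\leq1$ on $V_\RR$, supported in $\mathcal R$ and with $j$-th derivatives $O(Y^j)$, that vanishes within distance $1/Y$ of $\mathcal Z$ and equals $\mathbf 1_{\mathcal R}$ beyond distance $3/Y$. Then $Y^{-k}\ll Nx\ll1$ on the support of $w$, and
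\begin{equation}\label{smooth}
\mathcal M_\ell(\mathcal R_X)=\sum_{0\neq x\in L}w(x/X)F((x))+O(X^{n+\eps}/Y).
\end{equation}
We extend $w$ to $K_\RR$ with bounded support and the same bounds for the derivatives. Fix a smooth function $\phi$ supported in $[1,2]$ with $\int_0^\infty\phi(t^{-k})\dd t/t=1$. By \eqref{defg} the sum in \eqref{smooth} equals $\int S(\bP)\,{\rm d}^\times\bP$, where $\bP=(P_1,\ldots,P_\ell)$, ${\rm d}^\times\bP=\prod_i{\rm d}P_i/P_i$ and
\begin{equation}\label{defS}
S(\bP):=\sum_{0\neq x\in L}w\Bigl(\frac xX\Bigr)\sum_{\fm\fn_1\cdots\fn_\ell=(x)}g(\fm)\prod_{i=1}^\ell\phi\Bigl(\frac{N\fn_i}{P_i^k}\Bigr).
\end{equation}
This vanishes unless
\begin{equation}\label{range}
P_1,\ldots,P_\ell\geq1/2,\qquad P_0:=X/(P_1\cdots P_\ell)\gg1.
\end{equation}

Fix $\eta>0$, sufficiently small in terms of $k$. We call $\bP'$ a \emph{rescaling} of $\bP$ if $P_1'\cdots P_\ell'=P_1\cdots P_\ell$, and for each $i$ either $P_i'=P_i$ or $\min(P_i,P_i')\geq X^{\eta/(2\ell)}$.

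\begin{lemma}\label{rescale}
There is $\delta=\delta(k,\ell)>0$ such that every $\bP$ satisfying \eqref{range} and $P_0\leq X^\eta$ has a rescaling $\bP'$ with
$$\max_{1\leq i\leq\ell}P_i'\geq X^{r/k+\eta/2},\qquad S(\bP)-S(\bP')\ll Y^{O(1)}X^{n-\delta}.$$
\end{lemma}

For the proof we pass from ideals to elements. By the unit theorem there is a smooth function $u$ on $K_\RR^\times$, invariant under positive scalars and supported on $|y|^k\ll Ny$, with $\sum_{\epsilon\in\OO^\times}u(\epsilon y)=1$. Write $\fn_i=y_i\fc_i^{-1}$, where $\fc_i$ runs through fixed integral representatives of the class group and $y_i\in\fc_i$ is weighted by $u(y_i)$. Fix a positive integer $c_0$ lying in all products $\fc_1\cdots\fc_\ell$, and define $y_0\in\OO$ by $c_0x=y_0y_1\cdots y_\ell$.

Given the $\fc_i$, the factor $g(\fm)$ depends only on $y_0$; we read it as $0$ if $\fm$ is not integral. The conditions $y_i\in\fc_i$ and $x\in L$ amount to $y_0\cdots y_\ell\in V$ together with congruences to a fixed modulus $q_0\in\mathbb N$. The remaining weight is the value at $z_i=y_i/P_i$ of
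$$w(z_0\cdots z_\ell/c_0)\prod_{i=1}^\ell u(z_i)\phi(Nz_i/N\fc_i).$$
This function does not depend on $\bP$, and it is supported in a fixed compact subset of $K_\RR\times(K_\RR^\times)^\ell$. Expanding it into a Fourier series, we write $S(\bP)$ as a linear combination of sums
\begin{equation}\label{defT}
T(\bP)=\sum_{y_0}\gamma(y_0)\sum_{\substack{y_i\equiv v_i\,(q_0)\ (1\leq i\leq\ell)\\ y_0y_1\cdots y_\ell\in V}}\ \prod_{i=1}^\ell w_i\Bigl(\frac{y_i}{P_i}\Bigr).
\end{equation}
Here $\gamma\ll X^\eps$ is supported on $0<|y_0|\ll P_0$, and the $w_i$ are smooth and supported in a fixed compact subset of $K_\RR^\times$. We shall need only $O_{k,\ell}(1)$ derivatives of the $w_i$, and we normalize these to be bounded by $1$. The absolute values of the coefficients then have sum $\ll Y^{O(1)}$. All these data depend on $\bP$ only through $P_0$. So it suffices to find $\bP'$, independent of the data, with $T(\bP)-T(\bP')\ll X^{n-\delta}$.

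For $I\subseteq\{1,\ldots,\ell\}$ put
$$\beta_\bP(b)=\sum_{\substack{\prod_{i\in I}y_i=b\\ y_i\equiv v_i\,(q_0)}}\ \prod_{i\in I}w_i\Bigl(\frac{y_i}{P_i}\Bigr).$$
This is $O(X^\eps)$ and supported on $0<|b|\leq B$, for some $B\asymp\prod_{i\in I}P_i$.

\begin{lemma}\label{flatlemma}
Fix $\vartheta>0$ in terms of $k$ and $\ell$. Suppose that $\prod_{i\in I}P_i=\prod_{i\in I}P_i'$, and that for each $i\in I$ either $P_i=P_i'$ or $\min(P_i,P_i')\geq X^{4\vartheta}$. Then $\beta_\bP-\beta_{\bP'}$ is $X^\vartheta$-flat.
\end{lemma}

\textbf{Proof.} Let $\xi=\mu/q+z$ with $\mu\in\OO^\vee$, $q\leq X^\vartheta$ and $|z|\leq X^\vartheta/B$. In $\sum_b\beta_\bP(b)\psi(\xi b)$ fix the variables $y_i$ with $P_i=P_i'$. Split the others into classes modulo $qq_0$, which fixes $\psi(\mu b/q)$, and apply Poisson summation. As a function of the $y_i/P_i$, the weight, including the factor $\psi(zb)$, has $j$-th derivatives $O(X^{j\vartheta})$. Since $P_i/q\geq X^{3\vartheta}$, the non-zero frequencies are negligible. After the substitution $y_i=P_iz_i$, the zero frequency depends only on the product of the $P_i$ concerned. It is therefore the same for $\bP$ and $\bP'$. \qed\\

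\textbf{Proof of Lemma \ref{rescale}.} We may assume that $P_1\geq\ldots\geq P_\ell$. If $P_1\geq X^{r/k+\eta/2}$, we take $\bP'=\bP$. So assume the contrary. In particular $P_1<X^{1/3+\eta}$.

Suppose first that some subproduct of $P_1\cdots P_\ell$ lies in $[X^{1/3+\eta},X^{2/3-2\eta}]$. The complementary product is then also at least $X^{1/3+\eta}$. Taking the smaller of the two, we find $I$ with $X^{1/3+\eta}\leq\prod_{i\in I}P_i\ll X^{1/2}$. Let $j=\min I$, so that $P_j\geq X^{1/(3\ell)}$. Put $P_i'=\min(P_i,X^{\eta/(2\ell)})$ for $i\in I\setminus\{j\}$ and $P_i'=P_i$ for $i\notin I$, and choose $P_j'$ so as to preserve the product. This is a rescaling with $P_j'\geq X^{1/3+\eta/2}$.

The difference $T(\bP)-T(\bP')$ is a bilinear form in $a=y_0\prod_{i\notin I}y_i$ and $b=\prod_{i\in I}y_i$ with coefficients $O(X^\eps)$. We can take $A\asymp X/B$ with $B\leq A\leq B^{2-\eta}$, and the coefficient $\beta_\bP-\beta_{\bP'}$ is $X^{\eta/(8\ell)}$-flat by Lemma \ref{flatlemma}. As $n/r\geq2$, Lemma \ref{bilinear} gives the required bound.

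Suppose now that there is no such subproduct. The sequence $P_2,\ P_2P_3,\ \ldots,\ P_2\cdots P_\ell$ starts below the above interval and ends above it, so it jumps across it. Hence $\ell\geq3$ and
\begin{equation}\label{third}
X^{1/3-3\eta}<P_3\leq P_2\leq P_1<X^{1/3+\eta}.
\end{equation}
If $r/k<3/10$, this contradicts $P_1<X^{r/k+\eta/2}$. So $(k,n)=(3,2)$. We put $P_1'=P_1X^{4\eta}$, $P_2'=P_2X^{-4\eta}$ and $P_i'=P_i$ for $i\geq3$. In the next section we show that
\begin{equation}\label{tri}
T(\bP)-T(\bP')\ll X^{39/20+O(\eta)},
\end{equation}
with an absolute constant in the exponent. This completes the proof. \qed

\section{A trilinear sum}

This section is devoted to \eqref{tri}. We write $U_1\preccurlyeq U_2$ for $U_1\ll X^{O(\eta)}U_2$. By \eqref{third} there are $\preccurlyeq1$ choices for $y_0,y_4,\ldots,y_\ell$. We fix them and put $\xi=\xi_0y_0y_4\cdots y_\ell\in\OO^\vee$, where $W_0=\ZZ\xi_0$, so that $0<|\xi|\preccurlyeq1$. With $I=\{1,2,3\}$ and $\theta\in\RR/\ZZ$ let
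$$E_\bP(\theta)=\sum_b\beta_\bP(b)\psi(\theta\xi b),\qquad E=E_\bP-E_{\bP'}.$$
We need to show that $\int_0^1E(\theta)\dd\theta\preccurlyeq X^{39/20}$. Everything we prove for $E_\bP$ holds equally for $E_{\bP'}$.

We begin with a pointwise bound. Let $\langle\cdot\rangle$ be the distance to the nearest integer, and put $H(\theta)=\min_{t\in\mathbb N}(t+X\langle t\theta\rangle)$. By Poisson summation, the sum over $y_3$ is negligible unless $\|\theta q_0\xi y_1y_2\|\preccurlyeq X^{-1/3}$. Writing $q_0\xi y_1y_2$ in a basis of $\OO^\vee$ and using the divisor bound, we obtain
$$E_\bP(\theta)\preccurlyeq X\,\bigl|\{h\in\ZZ:|h|\preccurlyeq X^{2/3},\ \langle\theta h\rangle\preccurlyeq X^{-1/3}\}\bigr|^3.$$
This set corresponds to the points of the unimodular lattice $\{(h,\theta h-j):h,j\in\ZZ\}$ in a rectangle. If these points are not collinear, their number is $\preccurlyeq X^{1/3}$. Otherwise they are multiples of one point, and their number is $\preccurlyeq1+X^{2/3}/H(\theta)$. Moreover, Lemma \ref{flatlemma} with $\vartheta=1/15$ gives $E(\theta)\ll1$ if $H(\theta)\leq X^{1/20}$. Hence
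\begin{equation}\label{pointwise}
E(\theta)\preccurlyeq X^2+X^3H(\theta)^{-3}\,\mathbf 1_{H(\theta)>X^{1/20}}.
\end{equation}
The set $H(\theta)\leq U$ has measure $O(U^2/X)$, so the second term has integral $O(X^{39/20})$.

Let $Q=X^{11/20}$, and let $\mathcal Q$ be the set of primes in $[Q,2Q]$ that are inert in $K$. By Chebotarev's theorem $\Sigma:=\sum_{p\in\mathcal Q}(p-1)\gg Q^2/\log Q$. Following \cite{Ju}, we approximate the constant function $1$ by
$$\mathcal J(\theta)=\frac X{2\Sigma}\sum_{p\in\mathcal Q}\sum_{u=1}^{p-1}\mathbf 1_{\langle\theta-u/p\rangle\leq1/X}.$$
The fractions $u/p$ are $\gg Q^{-2}$ apart, so $\mathcal J\preccurlyeq1$. The mean of $\mathcal J$ is $1$, and its $h$-th Fourier coefficient is $\ll\Sigma^{-1}Q\log(2|h|)\min(1,X/|h|)$ for $h\neq0$. Thus $\int_0^1|1-\mathcal J|^2\preccurlyeq X/Q^2$, and \eqref{pointwise} gives
\begin{equation}\label{jutila}
\int_0^1E(\theta)(1-\mathcal J(\theta))\dd\theta\preccurlyeq X^{5/2}Q^{-1}+X^{39/20}\ll X^{39/20}.
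\end{equation}

It remains to bound $\int_0^1E_\bP\,\mathcal J$, which is the average over $|z|\leq1/X$ of
$$\mathcal E:=\frac1\Sigma\sum_{p\in\mathcal Q}\sum_{u=1}^{p-1}E_\bP\Bigl(\frac up+z\Bigr).$$
We identify $\OO/p\OO$ and $\OO^\vee/p\OO^\vee$ with $\FF=\FF_{p^3}$. Non-zero elements of size $o(Q)$, such as $\xi$ and the $y_i$, are non-zero in $\FF$. Put
$$G(z_1,z_2,z_3)=w_1(z_1)w_2(z_2)w_3(z_3)\,\psi(z\xi P_1P_2P_3z_1z_2z_3).$$
Poisson summation modulo $pq_0$ shows that $\mathcal E$ is a constant multiple of
\begin{equation}\label{poisson}
\frac1\Sigma\sum_{p\in\mathcal Q}\frac{(P_1P_2P_3)^3}{p^9}\sum_{\boldsymbol\mu\in(\OO^\vee)^3}\psi\Bigl(\frac{\bar p\sum_i\mu_iv_i}{q_0}\Bigr)\,\mathfrak S_p(\boldsymbol\mu)\,\widehat G\Bigl(\frac{P_1\mu_1}{pq_0},\frac{P_2\mu_2}{pq_0},\frac{P_3\mu_3}{pq_0}\Bigr),
\end{equation}
where $p\bar p\equiv1\pmod{q_0}$ and
$$\mathfrak S_p(\boldsymbol\mu)=\sum_{u\in\FF_p^\times}\ \sum_{y_1,y_2,y_3\in\FF^\times}e\Bigl(\frac{\Tr(u\xi y_1y_2y_3+\mu_1y_1+\mu_2y_2+\mu_3y_3)}p\Bigr).$$
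(A factor $\bar q_0$ has been absorbed by rescaling $u$ and the $y_i$.) With a negligible error we truncate at $|\mu_i|\preccurlyeq QX^{-1/3}$. This leaves $\preccurlyeq T^3$ triples, where $T=Q^3/X$. Choose a positive integer $c_1\preccurlyeq1$ such that $y=c_1\mu_1\mu_2\mu_3/\xi$ always lies in $\OO$. Then $|y|\preccurlyeq T$. We claim that for $\boldsymbol\mu\neq0$ in this range
\begin{equation}\label{charsum}
\mathfrak S_p(\boldsymbol\mu)=p^5\Bigl(\frac{D(y)}p\Bigr)+O(p^4),\qquad D(y):=2\Tr(y^2)-(\Tr y)^2.
\end{equation}

If some $\mu_i$ vanishes, then $D(y)=0$. The sum over this $y_i$ equals $-1$, and so does the subsequent sum over a variable with $\mu_j\neq0$. This proves \eqref{charsum} in that case. Otherwise we sum over $y_3$ and substitute $t=\mu_1y_1$, obtaining
$$\mathfrak S_p(\boldsymbol\mu)=p^3\sum_{u\in\FF_p^\times}\sum_{t\in\FF^\times}e\Bigl(\frac{\Tr(t+uy/t)}p\Bigr)+O(p).$$
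The double sum equals
$$\sum_{t\in\FF^\times/\FF_p^\times}(p\mathbf 1_{\Tr t=0}-1)(p\mathbf 1_{\Tr(y/t)=0}-1)=p^2(\nu-1)-p+1,$$
where $\nu$ is the number of classes $t$ with $\Tr t=\Tr(y/t)=0$. Denote the Frobenius conjugates of $t$ by $t,t',t''$, and similarly for $y$. On the plane $t+t'+t''=0$ we have
$$-tt't''\Tr(y/t)=y't^2+(y+y'-y'')tt'+yt'^2.$$
This is a non-zero binary form in $t,t'$ of discriminant $D(y)$. If $e_1,e_2$ is an $\FF_p$-basis of the plane, then the determinant $e_1e_2'-e_1'e_2$ of the change of variables is non-zero and fixed by Frobenius. So in rational coordinates the discriminant is $D(y)$ times a square in $\FF_p^\times$. Hence $\nu=1+(D(y)/p)$, and \eqref{charsum} follows.

We insert \eqref{charsum} and the bound $|\mathfrak S_p(0)|=(p-1)(p^3-1)^2\leq p^7$ into \eqref{poisson}. We split $p$ into classes modulo $q_0$ and remove the smooth weight by partial summation. This gives
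$$\mathcal E\preccurlyeq\frac{X^3}{Q^3}+Q^3+\frac{Q^3}{T^3}\max_{\mathcal Q'\subseteq\mathcal Q}\ \sum_{0<|y|\preccurlyeq T}\Bigl|\sum_{p\in\mathcal Q'}\Bigl(\frac{D(y)}p\Bigr)\Bigr|.$$
Each integer $D$ equals $D(y)$ for $\preccurlyeq T$ of these $y$. Indeed, $y^\circ=3y-\Tr y$ lies in the lattice of integers of trace zero, and $2\Tr((y^\circ)^2)=9D+3(\Tr y)^2$. The left-hand side is a fixed non-degenerate binary form. In our range it takes each non-zero value $\preccurlyeq1$ times and the value zero $\preccurlyeq T$ times, and the right-hand side vanishes for at most two values of $\Tr y$. By the inequalities of Cauchy and P\'olya--Vinogradov, the sum over $y$ is therefore
$$\preccurlyeq T^2\Bigl(\sum_{|D|\preccurlyeq T^2}\Bigl|\sum_{p\in\mathcal Q'}\Bigl(\frac Dp\Bigr)\Bigr|^2\Bigr)^{1/2}\preccurlyeq T^2(T^2Q+Q^3)^{1/2}\ll T^3Q^{1/2}.$$
Thus $\mathcal E\preccurlyeq Q^{7/2}=X^{77/40}$. Together with \eqref{jutila} this proves \eqref{tri}.

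\section{The main term}\label{secL}

For an ideal $\fn$ of $p$-power norm let $\varpi_p(\fn)$ be the measure of the set of $x\in L\otimes\ZZ_p=\ZZ_p^n$ that generate $\fn\otimes\ZZ_p$. For $\fd$ of $p$-power norm, \eqref{rho} gives
\begin{equation}\label{varpi}
\sum_{\fd\mid\fn}\varpi_p(\fn)=\frac{\rho(\fd)}{N\fd}\ll(N\fd)^{-2/3}.
\end{equation}
For $\mathbf s=(s_0,\ldots,s_\ell)$ with $\Re s_i\geq-1/10$ we may therefore define
$$I_p(\mathbf s)=\sum\frac{g_p(\fm)\,\varpi_p(\fm\fn_1\cdots\fn_\ell)}{(N\fm)^{s_0}(N\fn_1)^{s_1}\cdots(N\fn_\ell)^{s_\ell}},$$
summed over ideals of $p$-power norm. The terms with $N(\fm\fn_1\cdots\fn_\ell)\geq p^2$ contribute $O(p^{-11/10})$. Let $a_p$ be the number of ideals of norm $p$. For large $p$, \eqref{varpi} shows that $\varpi_p(\mathfrak p)=1/p+O(p^{-4/3})$ for each such ideal, and that $\varpi_p(\OO)=1-a_p/p+O(p^{-4/3})$. Hence
$$I_p(\mathbf s)=1-\frac{a_p}p+\sum_{i=1}^\ell\frac{a_p}{p^{1+s_i}}+O(p^{-11/10}).$$
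Let $\zeta_{K,p}$ be the Euler factor of $\zeta_K$ at $p$, let $\kappa=\res_{s=1}\zeta_K(s)$, and put $\varpi(\fn)=\kappa^{-1}\prod_p\zeta_{K,p}(1)\varpi_p(\fn_p)$. For $\Re s_i>0$ we then have
\begin{equation}\label{multi}
Z(\mathbf s):=\sum\frac{g(\fm)\,\varpi(\fm\fn_1\cdots\fn_\ell)}{(N\fm)^{s_0}\prod_i(N\fn_i)^{s_i}}=\frac{\mathcal H(\mathbf s)}\kappa\prod_{i=1}^\ell\zeta_K(1+s_i),
\end{equation}
where
$$\mathcal H(\mathbf s)=\prod_pI_p(\mathbf s)\,\zeta_{K,p}(1)\prod_{i=1}^\ell\zeta_{K,p}(1+s_i)^{-1}$$
is holomorphic and bounded for $\Re s_i\geq-1/10$. This continues $Z$ meromorphically, with polynomial growth on vertical lines. If $\Re s_i>0$ for $i\neq1$, then \eqref{varpi} gives
\begin{equation}\label{residue}
\res_{s_1=0}Z(\mathbf s)=\prod_pI_p(s_0,0,s_2,\ldots,s_\ell)=\sum_{\fm,\fn_2,\ldots,\fn_\ell}\frac{\rho(\fd)}{N\fd}\,\frac{g(\fm)}{(N\fm)^{s_0}\prod_{i\geq2}(N\fn_i)^{s_i}},
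\end{equation}
where $\fd=\fm\fn_2\cdots\fn_\ell$. By Mertens' theorem for $K$ we have $\prod_p(1-1/p)\zeta_{K,p}(1)=\kappa$. Together with \eqref{defg} and the product formula, this shows that the products \eqref{defZ} converge and that
$$Z(s,\ldots,s)=|c|^sZ_\ell(s),\qquad C_\ell=\kappa^{\ell-1}\mathcal H(0)>0.$$
This proves the assertions made before Theorem \ref{thm1}.

Define $\Omega$ by $\int_{V_\RR}w(x)h(Nx)\dd x=\int_0^\infty\Omega(t)h(t)\dd t/t$ for all continuous $h$. In polar coordinates one sees that $\Omega$ is smooth and supported on $Y^{-k}\ll t\ll1$. Its Mellin transform $\widetilde\Omega(s)=\int w(x)(Nx)^s\dd x$ is $O_j(Y^{O_j(1)}(1+|s|)^{-j})$ for $|\Re s|\leq1$. We compare $S(\bP)$ with
$$M(\bP):=X^n\sum_\fn\varpi(\fn)\,\Omega\Bigl(\frac{N\fn}{X^k}\Bigr)\sum_{\fm\fn_1\cdots\fn_\ell=\fn}g(\fm)\prod_{i=1}^\ell\phi\Bigl(\frac{N\fn_i}{P_i^k}\Bigr),$$
which also vanishes outside \eqref{range}. By Mellin inversion,
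\begin{equation}\label{mellin}
M(\bP)=X^n\int_{(\eps)}\!\!\cdots\int_{(\eps)}Z(\mathbf s)\,\widetilde\Omega(s_0)P_0^{ks_0}\prod_{i=1}^\ell\widetilde\phi(s_i-s_0)P_i^{ks_i}\,\frac{{\rm d}s_0\cdots{\rm d}s_\ell}{(2\pi i)^{\ell+1}}.
\end{equation}
We claim that, for some $\delta_0=\delta_0(k,\ell)>0$ and all $\bP$,
\begin{equation}\label{compare}
S(\bP)-M(\bP)\ll Y^{O(1)}X^{n-\delta_0}.
\end{equation}

Suppose first that $P_0>X^\eta$. Then $N\fm\gg(P_0/Y)^k$ in \eqref{defS}, and \eqref{rho} and \eqref{gbound} give $S(\bP)\ll X^{n+\eps}(P_0/Y)^{-k/6}$. Shifting $s_0$ to $\Re s_0=-1/10$ in \eqref{mellin} gives $M(\bP)\ll Y^{O(1)}X^{n+\eps}P_0^{-k/10}$. So \eqref{compare} holds.

Suppose next that one of $P_1,\ldots,P_\ell$, say $P_1$, is at least $X^{r/k+\eta/2}$. Then $N\fd\ll X^{n-k\eta/2}$ for $\fd=\fm\fn_2\cdots\fn_\ell$ in \eqref{defS}. By Lemma \ref{typeI}, $S(\bP)$ equals
$$X^n\sum_{\fm,\fn_2,\ldots,\fn_\ell}g(\fm)\frac{\rho(\fd)}{N\fd}\prod_{i=2}^\ell\phi\Bigl(\frac{N\fn_i}{P_i^k}\Bigr)\int_{V_\RR}w(x)\,\phi\Bigl(\frac{X^kNx}{P_1^kN\fd}\Bigr)\dd x$$
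up to an acceptable error. By \eqref{residue} and Mellin inversion, this is exactly the contribution of the pole at $s_1=0$ when we shift $s_1$ to $\Re s_1=-1/10$ in \eqref{mellin}. The remaining integral is $\ll Y^{O(1)}X^{n+\eps}P_1^{-k/10}$. So \eqref{compare} holds again.

In all other cases let $\bP'$ be the rescaling from Lemma \ref{rescale}. We have just proved \eqref{compare} for $\bP'$, so it remains to compare $M(\bP)$ with $M(\bP')$. In \eqref{mellin} we shift every $s_i$ with $P_i\neq P_i'$ to $\Re s_i=-1/10$. The term in which the residue is taken in all these variables does not involve the corresponding $P_i$. As $P_0=P_0'$, it is the same for $\bP$ and $\bP'$. Every other term is $\ll Y^{O(1)}X^{n+\eps-k\eta/(20\ell)}$. This establishes \eqref{compare}.

The region \eqref{range} has measure $O((\log X)^\ell)$ with respect to ${\rm d}^\times\bP$, and
$$\int M(\bP)\,{\rm d}^\times\bP=X^n\sum_\fn\varpi(\fn)F(\fn)\,\Omega\Bigl(\frac{N\fn}{X^k}\Bigr)=\int_{(\eps)}|c|^sZ_\ell(s)\,\widetilde\Omega(s)X^{n+ks}\,\frac{{\rm d}s}{2\pi i}.$$
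We move the contour to $\Re s=-1/10$. In the residue at $s=0$ we replace $w$ with $\mathbf 1_{\mathcal R}$. This costs $O(X^{n+\eps}Y^{-1/2})$ by Cauchy's inequality, since all powers of $\log|f|$ are locally integrable. Combining this with \eqref{smooth} and \eqref{compare}, and decreasing $\delta_0$ if necessary, we conclude that
$$\mathcal M_\ell(\mathcal R_X)=\res_{s=0}\Bigl(Z_\ell(s)X^{n+ks}\int_{\mathcal R}|f(\bx)|^s\dd\bx\Bigr)+O\bigl(X^{n+\eps}(Y^{-1/2}+Y^{O(1)}X^{-\delta_0})\bigr).$$
Theorem \ref{thm1} follows on taking $Y$ to be a sufficiently small power of $X$.

\end{document}
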